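# Iterated product sets with shifts and an unbalanced unit equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanson, Roche-Newton and Zhelezov proved that $\max\{|A^{(k)}|,|(A+u)^{(k)}|\}\ge |A|^b$ for $A\subset\mathbb Q$ and $u\in\mathbb Q^*$, with $k=2^{O(b^2\log b)}$. We prove, in every field of characteristic zero, that $k=(2b/a)^{O(a)}$ factors force $|A^{(k)}|\ge|A|^a$ or $|(A+u)^{(k)}|\ge |A|^b$, for $1\le a\le b$ and $A$ not too small. For $a=b$ this gives $k=2^{O(b)}$, which is optimal for a statement uniform in $A$. For fixed $a$ the bound is polynomial in $b$. The main tool is a new bound for the number of solutions of $x+y=1$ when $x$ and $y$ lie in groups of different ranks. The method also gives $\max\{|kA|,|A^{(k)}|\}\ge|A|^{c\log k/\log\log k}$ for real and complex sets, matching the construction of Bloom, Sawin, Schildkraut and Zhelezov.

## 1. Introduction

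Throughout, $F$ is a field of characteristic zero, $A\subset F$ is finite and nonempty, and $u\in F^*$. We write $A^{(k)}$ and $kA$ for the $k$-fold product set and sumset. The rank of a group $\Gamma\le F^*$ is $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$. The constants $C,c>0$ and all implied constants are absolute, and may differ between statements.

### Previous results

Hanson, Roche-Newton and Zhelezov [HRZ] proved that, for $F=\mathbb Q$,
$$\max\{|A^{(k)}|,|(A+u)^{(k)}|\}\ge |A|^b \tag{1}$$
with $k=2^{O(b^2\log b)}$. (Trivial cases such as $A=\{0,-u\}$ must be excluded.) Mudgal [M1] obtained $k=2^{O(b\log b)}$ for integer sets, up to a factor depending on $k$ in (1).

Harrison, Mudgal and Schmidt [HMS, Corollary 1.4] proved a qualitative version over $\mathbb C$. They used the weak polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [GGMT]. They also showed [HMS, Theorem 2.1] that if $A$ lies in a group of rank $r$, then $|(A+u)^{(t)}|$ and $|tA|$ are at least $c(t)^{r+1}|A|^t$, for an unspecified $c(t)>0$.

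The model for (1) is the theorem of Bourgain and Chang [BC] on $\max\{|kA|,|A^{(k)}|\}$. For integers, Pálvölgyi and Zhelezov [PZ] obtained the exponent $c\log k/\log\log k$. For real sets, the best exponent I know of is $(\log k)^c$, which follows from [M2] and [GGMT]. Bloom, Sawin, Schildkraut and Zhelezov [BSSZ, Theorem 1.4] constructed, for each $k\ge3$, arbitrarily large real sets with exponent at most $C\log k/\log\log k$. They suggested that this is the true order.

### New results

**Theorem 1.** *Let $1\le a\le b$ be real. If $k\ge (2b/a)^{Ca}$ and $|A|\ge(2b/a)^C$, then*
$$|A^{(k)}|\ge |A|^a\qquad\text{or}\qquad |(A+u)^{(k)}|\ge|A|^b .$$

For example, suppose $|A|\ge k\ge 2^{Ca}$ and $|A^{(k)}|<|A|^a$. Then $|(A+u)^{(k)}|\ge|A|^{(a/2)k^{1/(Ca)}}$, so the exponent grows as a power of $k$.

**Corollary 2.** *If $b\ge1$, $k\ge 2^{Cb}$ and $|A|\ge5$, then (1) holds. For $F\subseteq\mathbb R$ it suffices that $|A|\ge3$.*

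Corollary 2 is optimal up to the value of $C$. Indeed, if $|A|=n$ then both product sets have at most $(k+1)^n$ elements. So (1) for any one fixed set requires $k$ to be exponential in $b$. This does not decide whether a smaller $k$ works when $|A|$ is large in terms of $b$, and I do not settle that question.

Beukers and Schlickewei [BS] proved that $x+y=1$ has at most $2^{8(r+s+1)}$ solutions with $x$ and $y$ in groups of ranks $r$ and $s$. Combined with [GGMT] as in Section 7, their bound is enough for Corollary 2. However, it gives only $k=2^{O(b)}$ in Theorem 1, whatever the value of $a$. We replace it by a bound that is polynomial in $s$.

**Theorem 3.** *Let $\Gamma_1,\Gamma_2\le F^*$ have ranks at most $r$ and $s$. The number of $(x,y)\in\Gamma_1\times\Gamma_2$ with $x+y=1$ is at most*
$$\Big(2+\frac{s}{r+1}\Big)^{C(r+1)}.$$

We also make the bound of [HMS] quantitative.

**Theorem 4.** *Let $t\ge2$ be an integer and $A\subset F^*$.*

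*(i) If $A$ lies in a coset of a group of rank at most $r$, then $|(A+u)^{(t)}|$ and $|tA|$ are both at least $\big(|A|/t^{C(r+1)}\big)^t$.*

*(ii) If $|AA|\le K|A|$, then both are at least $\big(|A|/(2K)^{C\log t}\big)^t$.*

Together with [BSSZ], the next theorem determines the order of the iterated sum-product exponent over $\mathbb R$ and $\mathbb C$.

**Theorem 5.** *For all $k\ge3$, we have $\max\{|kA|,|A^{(k)}|\}\ge |A|^{c\log k/\log\log k}$.*

Besides textbook facts, the proofs use three results, each stated where it is needed: Zagier's height inequality [Z], the sparsification theorem of Batson, Spielman and Srivastava [BSS], and [GGMT, Theorem 1.3].

## 2. Preliminaries

**Specialisation.** It suffices to prove Theorems 3 and 4(i) in number fields. To see this, take the set $A\cup\{u\}$, or the coordinates of any finite set of solutions of $x+y=1$. Form the $\mathbb Q$-algebra generated by these elements, their inverses, and the inverses of their nonzero differences. By the Nullstellensatz it has a homomorphism to a number field. This keeps the elements distinct and nonzero. It does not increase ranks, or the sizes of sumsets and product sets. In Sections 2–6 we therefore work in a number field $L$.

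**Heights.** Give each place $v$ of $L$ the mass $\mu(v)=[L_v:\mathbb Q_v]/[L:\mathbb Q]$, and let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. We suppress $v$, and write $\int$ and $\|\cdot\|$ for the integral and $L^1$ norm with respect to $\mu$.

The archimedean places have total mass $1$. We write $\mathbf 1_\infty$ for their indicator and $\int_\infty$ for the integral over them. At each of them we fix an embedding of $L$ in $\mathbb C$ inducing it.

For $x\in L^*$, let $\ell(x)$ be the function $v\mapsto\log|x|_v$. The product formula says $\int\ell(x)=0$. The Weil height is
$$h(x)=\int\log^+|x|=\tfrac12\|\ell(x)\|.$$
If $\Gamma$ has rank $r$, then $\ell(\Gamma)$ spans a real space of dimension at most $r$. We also have
$$\big|\log^+|1-x|-\log^+|x|\big|\le(\log 2)\mathbf 1_\infty. \tag{2}$$

We use three elementary facts.

* *Packing.* In a normed space of dimension $r$, a $\rho$-separated subset of a ball of radius $R$ has at most $(1+2R/\rho)^r$ points. Hence the ball splits into at most $(1+4R/\rho)^r$ sets of diameter at most $\rho$.
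* *Selection.* A finite directed graph with out-degrees at most $\Delta$ has an independent set containing at least a proportion $1/(2\Delta+1)$ of its vertices. This follows from Turán's theorem.
* For real numbers with $0\le g\le|y_1|$,
$$|y_1+\dots+y_d|\ge g-\sum_{j\ge2}\min(g,|y_j|). \tag{3}$$

## 3. Points that are close together

For $z\in\mathbb C^*$, put $w(z)=z$ if $|z|\le1$, and $w(z)=1/\bar z$ otherwise. For $z\in L\setminus\{0,1\}$, put
$$q_z=\log^+|z|-\log|1-z|.$$
Then $\int q_z=h(z)$. At finite places $q_z\ge0$. At archimedean places $q_z=-\log|1-w(z)|\ge-\log2$.

For $0<\tau<1/2$, let $W_z$ be the set of archimedean places where $|1-w(z)|<\tau$. Write
$$q_z=\sigma_z+p_z,$$
where $\sigma_z=q_z$ at the archimedean places outside $W_z$, and $\sigma_z=0$ elsewhere. Thus $p_z\ge0$ and $|\sigma_z|\le\Lambda:=\log(1/\tau)$. We write $\sigma'_z,p'_z$ for the same functions defined with $4\tau$ in place of $\tau$.

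The next lemma is a form of Bilu's equidistribution theorem [B]. Its proof uses a regularised energy, in the spirit of Favre and Rivera-Letelier [FR].

**Lemma 6.** *Let $\tau$ be sufficiently small. Let $Z\subset L\setminus\{0,1\}$ be finite, with $h(z/z')\le\tau^2$ for all $z,z'\in Z$. Let $\varphi$ be a real function on the places with $|\varphi|\le1$. Then all but $O(\tau^{-2})$ elements $z\in Z$ satisfy*
$$\Big|\int_\infty\operatorname{Re}w(z)\Big|\le\tau^{1/3},\qquad \mu(W_z)\le\tau^{1/3},\qquad\Big|\int\varphi\,\sigma_z\Big|\le\tau^{1/3}.$$

*Proof.* For $0<\eta\le1/2$ and $z\in\mathbb C^*$, define
$$\kappa_\eta(z)=-\log|1-(1-\eta)w(z)|=\sum_{j\ge1}\frac{(1-\eta)^j}{j}\operatorname{Re}\big(w(z)^j\big).$$
The kernel
$$\operatorname{Re}\big(w(z/z')^j\big)=e^{-j\,|\log|z|-\log|z'||}\cos\big(j(\arg z-\arg z')\big)$$
is a product of two positive semidefinite kernels. So it is positive semidefinite, and so is $\kappa_\eta(z/z')$. For $P=\kappa_\eta$ or $P=\operatorname{Re}w$, and finite nonempty $Y\subset\mathbb C^*$, Cauchy–Schwarz gives
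$$\big(\mathbb E_{z\in Y}P(z)\big)^2\le P(1)\,\mathbb E_{z,z'\in Y}P(z/z'). \tag{4}$$

For $|w|\le1$ and $0\le\rho\le1$ we have
$$|1-\rho w|^2-\rho|1-w|^2=(1-\rho)(1-\rho|w|^2)\ge0.$$
Hence, at archimedean places,
$$\kappa_\eta(z)\le q_z+\eta,\qquad \kappa_\eta(z)\le\kappa_{\eta'}(z)+\eta\quad(0<\eta'<\eta). \tag{5}$$

Let $\eta\in\{\tau^2,4\tau\}$, and let $Y\subseteq Z$ have at least $\tau^{-2}$ elements. Since $q_{z/z'}\ge0$ at finite places, (5) gives $\int_\infty\kappa_\eta(z/z')\le\tau^2+\eta$ for distinct $z,z'\in Y$. Also $\kappa_\eta(1)=\log(1/\eta)$. Therefore
$$\int_\infty\mathbb E_{z,z'\in Y}\,\kappa_\eta(z/z')\le3\eta\log(1/\eta). \tag{6}$$
Every term of the series for $\kappa_\eta$ has a nonnegative double average. Thus $\mathbb E\operatorname{Re}w(z/z')\le2\,\mathbb E\,\kappa_\eta(z/z')$.

Consider the four quantities
$$\int_\infty\kappa_{4\tau}(z),\qquad\int_\infty\kappa_{\tau^2}(z),\qquad\int_\infty\varphi\,\kappa_{\tau^2}(z),\qquad\int_\infty\operatorname{Re}w(z).$$
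By (4), (6) and Cauchy–Schwarz over the places, the average of each over $Y$ has absolute value at most $4\sqrt\tau\Lambda$. This holds for every $Y$ of size at least $\tau^{-2}$. So each quantity exceeds $4\sqrt\tau\Lambda$ for fewer than $\tau^{-2}$ elements $z$, and the same holds for its negative. Discard these at most $8\tau^{-2}$ elements, and let $z$ be any other.

By (5), the function $\kappa_{\tau^2}(z)-\kappa_{4\tau}(z)+4\tau$ is nonnegative. On $W_z$ it is at least $\log2$, because there
$$|1-(1-\tau^2)w(z)|\le2\tau,\qquad |1-(1-4\tau)w(z)|\ge4\tau.$$
Hence $\mu(W_z)\ll\sqrt\tau\Lambda$.

Finally, $|\sigma_z-\kappa_{\tau^2}(z)|$ is at most $2\Lambda$ on $W_z$, and at most $2\tau$ at the other archimedean places. So $|\int\varphi\sigma_z|\ll\sqrt\tau\Lambda^2$. All three bounds follow for small $\tau$. ∎

From now on $t\ge2$ is an integer and $\tau=t^{-C_0}$, where $C_0$ is a sufficiently large absolute constant.

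**Lemma 7.** *Let $X\subset L\setminus\{0,1\}$ be finite and nonempty, with $h(x/x')\le\tau^2$ for all $x,x'\in X$. There is $X'\subseteq X$ with $|X'|\gg\tau^2|X|$ such that*
$$\Big\|\sum_{i=1}^d e_i\,\ell(1-x_i)\Big\|\ge\frac1{20}$$
*whenever $2\le d\le2t$, the $x_i\in X'$ are distinct, $e_i=\pm1$ and $\sum e_i=0$.*

*Proof.* If $|X|\ll\tau^{-2}$, take a singleton. Otherwise discard the primitive sixth roots of unity and the $O(\tau^{-2})$ elements with $\mu(W_x)>\tau^{1/3}$.

Zagier's inequality [Z] states that $h(x)+h(1-x)\ge\frac12\log\frac{1+\sqrt5}2>0.24$ for algebraic $x$ other than $0$, $1$ and the primitive sixth roots of unity. We have $\|q_x\|\ge h(x)$ and $\|q_x\|\ge2h(1-x)-h(x)$. So each remaining $x$ satisfies
$$\|q_x\|\ge\tfrac12\big(h(x)+h(1-x)\big)>\tfrac1{10}. \tag{7}$$

Fix $x$. Apply Lemma 6 to $X$ with $\varphi=\operatorname{sgn}\sigma_x$. Apply it also to $\{x'/x:x'\in X,\ x'\ne x\}$ with $\varphi=1$ and parameter $4\tau$. All but $O(\tau^{-2})$ elements $x'$ then satisfy
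$$\Big|\int(\operatorname{sgn}\sigma_x)\,\sigma_{x'}\Big|\le\tau^{1/3},\qquad\Big|\int\sigma'_{x'/x}\Big|\le(4\tau)^{1/3}. \tag{8}$$
By selection, there is $X'$ with $|X'|\gg\tau^2|X|$ in which (8) holds for all $x\ne x'$.

We claim that $m:=\min(p_x,p_{x'})$ satisfies $m\le2p'_{x'/x}$ at every place. We may assume $m>0$. At a finite place this forces $|x|=|x'|=1$ and $|x-x'|\le e^{-m}$, so $p'_{x'/x}\ge m$. At an archimedean place it forces $m>\Lambda$ and $|x|,|x'|\ge\frac12$. Then
$$|x-x'|\le4e^{-m}\max(|x|,|x'|),$$
so $|1-w(x'/x)|\le4e^{-m}<4\tau$ and $p'_{x'/x}\ge m-\log4\ge m/2$. This proves the claim. For distinct $x,x'\in X'$ it gives
$$\int\min(p_x,p_{x'})\le2\Big(h(x'/x)-\int\sigma'_{x'/x}\Big)\ll\tau^{1/3}. \tag{9}$$

Put $P=\sum e_ip_{x_i}$ and $S=\sum e_i\sigma_{x_i}$. By (3) and (9),
$$\|P\|\ge\|p_{x_1}\|-O(t\tau^{1/3}).$$
Integrating $S$ against $\operatorname{sgn}\sigma_{x_1}$ and using (8), we get
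$$\|S\|\ge\|\sigma_{x_1}\|-O(t\tau^{1/3}).$$
The functions $P$ and $S$ can both be nonzero only on $\bigcup_i W_{x_i}$. This set has measure at most $2t\tau^{1/3}$, and $|S|\le2t\Lambda$. Hence
$$\|P+S\|\ge\|q_{x_1}\|-O(t^2\tau^{1/3}\Lambda).$$

Since $\sum e_i=0$,
$$\sum e_i\ell(1-x_i)=-(P+S)+\sum e_i\big(\log^+|x_i|-\log^+|x_1|\big).$$
The last sum has norm at most $4t\tau^2$. The lemma now follows from (7) when $C_0$ is large. ∎

## 4. Points of large height

For $x\in L\setminus\{0,1\}$, put $\lambda_x=\log^+(1/|1-x|)$, so that $\int\lambda_x=h(1-x)$. We bound the overlap of two such functions. Part (b) uses the classical Thue–Siegel method of an auxiliary polynomial and a Wronskian.

**Lemma 8.** *Let $x,x'\in L\setminus\{0,1\}$ be distinct.*

*(a) $\int\min(\lambda_x,\lambda_{x'})\le h(x/x')+\log4$.*

*(b) For integers $D\ge2$ and $n\ge12D$,*
$$\int\min(n\lambda_x,\lambda_{x'})\ll\frac nD\,h(x)+D\,h(x^n/x')+Dn.$$

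*Proof.* Call a place *close* if $\min(\lambda_x,\lambda_{x'})>(\log2)\mathbf 1_\infty$ there.

(a) We have $\min(\lambda_x,\lambda_{x'})\le q_{x'/x}+(\log4)\mathbf 1_\infty$ everywhere. At close places this follows from the triangle inequality, as in Lemma 7. At the others it follows from $q_{x'/x}\ge-(\log2)\mathbf 1_\infty$. Now integrate.

(b) Put $z=x^n/x'$ and $m=\lceil5n/(4D)\rceil\le n$. We seek a nonzero integer polynomial
$$G(T)=\sum_{0\le j<D}G_j(T),\qquad G_j(T)=\sum_{0\le i<m}c_{ij}T^{jn+i},$$
vanishing to order at least $n$ at $T=1$. This imposes $n$ linear equations on $Dm\ge5n/4$ unknowns. The coefficients of these equations are binomial coefficients of size at most $2^{Dn}$. Siegel's lemma gives a solution with $|c_{ij}|\le e^{O(Dn)}$.

Let $R(T)=\sum_j (x')^{-j}G_j(T)$, which is nonzero, and let $l$ be its order of vanishing at $x$. We show that $l\le n/2$.

The nonzero $G_j$ involve disjoint sets of monomials, so they are linearly independent. Their Wronskian $\Delta$ with respect to $T\,d/dT$ is therefore nonzero. It is a power of $T$ times a polynomial of degree at most $Dm$. Both $G$ and $R$ are nontrivial linear combinations of the nonzero $G_j$. Column operations thus give
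$$\operatorname{ord}_1\Delta\ge n-D,\qquad\operatorname{ord}_x\Delta\ge l-D.$$
As $x\ne0,1$, we obtain $l\le Dm-n+2D\le n/4+3D\le n/2$.

Write $G^{[l]}=G^{(l)}/l!$, and similarly for other polynomials. Consider the nonzero number
$$\xi=x^lR^{[l]}(x)=\sum_{i,j}c_{ij}\binom{jn+i}{l}x^iz^j .$$
At every place,
$$\log|\xi|\le m\log^+|x|+D\log^+|z|+O(Dn)\mathbf 1_\infty.$$
At a close place we use instead the expression
$$\xi=x^lG^{[l]}(x)+x^l\sum_j\big((x')^{-j}-1\big)G_j^{[l]}(x).$$
The expansion of $G^{[l]}$ in powers of $T-1$ has integer coefficients of size $e^{O(Dn)}$, and contains only exponents between $n/2$ and $Dn$. Moreover, $|x|$ and $|x'|$ equal $1$ at finite close places, and lie in $[\frac12,\frac32]$ at archimedean ones. Hence, at close places,
$$\log|\xi|\le-\min(n\lambda_x/2,\lambda_{x'})+O(Dn)\mathbf 1_\infty .$$
At all other places $\min(n\lambda_x/2,\lambda_{x'})\le n\mathbf 1_\infty$. So everywhere
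$$\min(n\lambda_x/2,\lambda_{x'})+\log|\xi|\le m\log^+|x|+D\log^+|z|+O(Dn)\mathbf 1_\infty .$$
Integrate, using the product formula and $m\ll n/D$. ∎

## 5. Separation of shifted products

**Proposition 9.** *Let $X\subset L\setminus\{0,1\}$ be a finite nonempty subset of a group of rank at most $r$, and let $t\ge2$. There are a set $X'\subseteq X$ with $|X'|\ge t^{-O(r+1)}|X|$ and numbers $H_x>0$ for $x\in X'$ with the following properties. The functions $f_x=\ell(1-x)/H_x$ satisfy $\|f_x\|\le t^{O(1)}$. For any two different $t$-element subsets $I,J$ of $X'$,*
$$\Big\|\sum_{x\in I}f_x-\sum_{x\in J}f_x\Big\|\ge\frac1{20}\qquad\text{and}\qquad\prod_{x\in I}(1-x)\ne\prod_{x\in J}(1-x).$$

*Proof.* Let $D=C_1t$, where $C_1$ is a large absolute integer.

Suppose first that at least half of the $x\in X$ have $h(x)\le D^2$. By packing, a proportion $t^{-O(r)}$ of these satisfy $h(x/x')\le\tau^2$ pairwise. Apply Lemma 7 to them and take $H_x=1$. The bound on $\|f_x\|$ follows from (2). The other two conclusions follow by cancelling $I\cap J$.

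Otherwise keep only the $x$ with $h(x)>D^2$, and put $H_x=h(x)$. By (2), $\|f_x\|\le4$. By packing and pigeonholing, there is $X'$ of the required size on which $\lfloor D^2\log H_x\rfloor$ is constant modulo $D^3$ and
$$\big\|\ell(x)/H_x-\ell(x')/H_{x'}\big\|\le D^{-2}\qquad(x,x'\in X'). \tag{10}$$

Take distinct $x,x'\in X'$ with $H_x\le H_{x'}$, and put $n=\lfloor H_{x'}/H_x\rfloor$. Either $H_{x'}/H_x\le e^{1/D^2}$ and $n=1$, or $H_{x'}/H_x\ge e^{D-1}$ and $n\ge D^2$. In both cases $H_{x'}-nH_x\ll H_{x'}/D^2$. With (10), this gives
$$h(x^n/x')\ll H_{x'}/D^2.$$
Apply Lemma 8(a) in the first case and Lemma 8(b) in the second. Since $nH_x\le H_{x'}\le2nH_x$ and $H_x>D^2$, we get
$$\int\min\Big(\frac{\lambda_x}{H_x},\frac{\lambda_{x'}}{H_{x'}}\Big)\le\frac2{H_{x'}}\int\min(n\lambda_x,\lambda_{x'})\ll\frac1D. \tag{11}$$

Write $f_x=f_x^+-f_x^-$ in terms of its positive and negative parts, so that $f_x^-=\lambda_x/H_x$. By (2) and (10),
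$$\int f_x^-\ge1-D^{-2},\qquad\|f_x^+-f_{x'}^+\|\ll D^{-2}.$$
Since $f_x^+=0$ wherever $f_x^->0$, we have
$$\min(f_x^-,|f_{x'}|)\le\min(f_x^-,f_{x'}^-)+|f^+_{x'}-f^+_x| .$$
By (11), the integral of this is $O(1/D)$ for all distinct $x,x'\in X'$.

Now let $x_1,\dots,x_d\in X'$ be distinct, with $d\le2t$. Let $e_i$ be real with $|e_i|\le|e_1|=1$. Applying (3) with $g=f^-_{x_1}$ gives
$$\Big\|\sum e_if_{x_i}\Big\|\ge1-O(t/D)\ge\tfrac12$$
for large $C_1$. This proves the separation. It also shows that any at most $2t$ of the $\ell(1-x)$ are linearly independent, so the products are distinct. ∎

**Proof of Theorem 3.** Let $X$ be any finite nonempty set of first coordinates of solutions. Apply Proposition 9 with $t=2+\lfloor s/(r+1)\rfloor$.

The functions $f_x$ lie in a space of dimension at most $s$. Their sums over $t$-element subsets of $X'$ are $\frac1{20}$-separated and have norm $t^{O(1)}$. If $|X'|\ge t$, packing gives
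$$(|X'|/t)^t\le\binom{|X'|}{t}\le t^{O(s)}.$$
In every case, then, $|X'|\le t^{1+O(s/t)}\le t^{O(r+1)}$. Hence $|X|\le t^{O(r+1)}$. ∎

**Proof of Theorem 4(i) for shifted products.** We may assume $|A|\ge2$. The set $X=(-A/u)\setminus\{1\}$ has at least $|A|/2$ elements and lies in a group of rank at most $r+1$. Also $u(1-X)\subseteq A+u$. Proposition 9 gives
$$|(A+u)^{(t)}|\ge\max\Big\{1,\binom{|X'|}t\Big\}\ge(|X'|/t)^t\ge\big(|A|/t^{O(r+1)}\big)^t.\qquad∎$$

## 6. Proof of Theorem 4(i) for sums

Let $E(B)$ count the solutions of $x_1+\dots+x_t=x_{t+1}+\dots+x_{2t}$ in a finite set $B$. We use an inequality of Chang [C]. Suppose $B$ is partitioned into sets $B_j$, and every solution has two of its variables in the same part. Then
$$E(B)^{1/t}\le\binom{2t}2\sum_jE(B_j)^{1/t}. \tag{12}$$
To prove this, identify the additive group generated by $B$ with some $\mathbb Z^d$. Let $\Phi$ and $\Phi_j$ be the exponential sums over $B$ and $B_j$. The union bound and Hölder's inequality give
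$$E(B)\le\binom{2t}2\sum_j\int_{\mathbb T^d}|\Phi_j|^2|\Phi|^{2t-2}\le\binom{2t}2\sum_jE(B_j)^{1/t}E(B)^{1-1/t}.$$

After dilating, assume that $A$ lies in a group $\Gamma\le L^*$ of rank at most $r$.

**Step 1: choosing $O(r+1)$ places.** By linear algebra, we can choose at most $r$ finite places whose valuations determine all finite valuations on $\Gamma$.

For the archimedean places we use [BSS, Theorem 3.1]. It says that if $y_i\in\mathbb R^d$ satisfy $\sum y_iy_i^{\mathsf T}=I$, then there are $\omega_i\ge0$, at most $4d$ of them nonzero, with $I\preceq\sum\omega_iy_iy_i^{\mathsf T}\preceq9I$.

Let $U$ be the space of functions on the archimedean places spanned by $1$ and the restrictions of $\ell(\Gamma)$. Take an $L^2(\mu)$-orthonormal basis $\psi_1,\dots,\psi_d$ of $U$, where $d\le r+1$. Apply the theorem to the vectors $\sqrt{\mu(v)}\,(\psi_1(v),\dots,\psi_d(v))$. We obtain a set $V$ of at most $4(r+1)$ archimedean places and weights $\omega_v\ge0$ such that
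$$\int_\infty f^2\le\sum_{v\in V}\omega_vf(v)^2\le9\int_\infty f^2\qquad(f\in U).$$
Taking $f=1$ shows that $\sum\omega_v\le9$. Therefore
$$\int_\infty|f|\le3\max_{v\in V}|f(v)|\qquad(f\in U). \tag{13}$$

Give each $x\in A$ at most $5(r+1)$ *labels*: its valuations at the chosen finite places, and the integers $\lfloor\log|x|_v\rfloor$ for $v\in V$. Pass to $A_0\subseteq A$, with $|A_0|\ge(2t)^{-4(r+1)}|A|$, on which each archimedean label is constant modulo $2t$.

For each chosen place, every solution counted by $E(A_0)$ has two variables with the same label there. Otherwise the largest term at that place would exceed the signed sum of the others in absolute value.

Partition $A_0$ into *cells* on which all labels are constant. Within a cell, $\ell(x/x')$ vanishes at all finite places, so $\|\ell(x/x')\|\le3$ by (13).

**Step 2: thinning a cell.** Let $Q$ be a cell. By packing, it has a subset of proportion $t^{-O(r)}$ on which $h(x/x')\le\tau^2$. For each $x$ in this subset, apply Lemma 6 to the ratios $x'/x$ with $x'\ne x$ in the subset. Selection then gives $Q'\subseteq Q$, with $|Q'|\ge t^{-O(r+1)}|Q|$, such that
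$$h(x'/x)\le\tau^2,\qquad\Big|\int_\infty\operatorname{Re}w(x'/x)\Big|\le\tau^{1/3}\qquad(x\ne x'\in Q').$$

Suppose that $\sum e_ix_i=0$, with distinct $x_i\in Q'$ and nonzero integers $e_i$ satisfying $1\le\sum|e_i|\le2t$. Put $z_i=x_i/x_1$. By Markov's inequality, all $|\log|z_i||$ are at most $\tau$ outside a set of places of measure at most $4t\tau$. At the remaining archimedean places, $|z_i-w(z_i)|\le3\tau$. Since $\sum e_iz_i=0$ and $|w|\le1$, it follows that
$$\Big|\int_\infty\sum e_i\operatorname{Re}w(z_i)\Big|\ll t^2\tau .$$
But $z_1=1$, so the left side is at least $1-2t\tau^{1/3}$. This is a contradiction for large $C_0$. Hence $Q'$ has only trivial solutions, and $E(Q')\le t!\,|Q'|^t$.

**Step 3: conclusion.** Let $B$ be the union of the sets $Q'$, so that $|B|\ge t^{-O(r+1)}|A|$. Applying (12) once for each label gives
$$E(B)^{1/t}\le(2t^2)^{5(r+1)}\sum_Q t\,|Q'|=t^{O(r+1)}|B|.$$
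By Cauchy–Schwarz, $|tA|\ge|B|^{2t}/E(B)\ge(|A|/t^{O(r+1)})^t$. ∎

## 7. From product sets to rank

The weak polynomial Freiman–Ruzsa theorem [GGMT, Theorem 1.3] states the following. If $Y\subset\mathbb Z^d$ is finite and $|Y+Y|\le K|Y|$, then some $Y'\subseteq Y$ with $|Y'|\ge K^{-O(1)}|Y|$ has affine dimension $O(\log K)$. By clearing denominators, the same holds in any $\mathbb Q$-vector space.

Let $W$ be the span of $Y'-Y'$ and $\pi_W$ the quotient map. Then $|\pi_W(Y)||Y'|\le|Y+Y'|\le K|Y|$. So, for an absolute constant $C_2\ge1$,
$$\dim W\le C_2\log K,\qquad\log|\pi_W(Y)|\le C_2\log K. \tag{14}$$

We apply this in $F^*\otimes\mathbb Q$, written additively. The preimage in $F^*$ of a subspace $W$ is a group of rank $\dim W$. For Theorem 1 we need far fewer cosets than one application of (14) provides, so we iterate it.

**Lemma 10.** *Let $B\subset F^*$ be finite and nonempty, let $k\ge4$, and put $R=\log|B^{(k)}|/\log k$. Then $B$ is covered by $\exp(O(Rk^{-c}))$ cosets of a group of rank $O(R)$.*

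*Proof.* The basic step uses dyadic pigeonholing, as in [BC] and [HRZ]. Suppose $Y$ is a finite subset of a $\mathbb Q$-vector space, $\log|2^lY|\le M$, and $1\le m\le l$. Some $j$ with $l-m\le j<l$ has $|2^{j+1}Y|\le e^{M/m}|2^jY|$. The sumset $2^jY$ contains a translate of $2^{l-m}Y$. So (14) gives a subspace $W$ with
$$\dim W\le C_2M/m,\qquad\log|2^{l-m}\pi_W(Y)|\le C_2M/m.$$

First apply this step to the image of $B$, with $l=\lfloor\log_2k\rfloor$, $m=\lceil l/2\rceil$ and $M=\log|B^{(k)}|$. The resulting bound $M_1=C_2M/m$ is $O(R)$.

Then apply the step repeatedly to the projected set, with $m=\lceil2C_2\rceil$. Each application at least halves the bound, and we can make at least $c'\log k-O(1)$ of them, for an absolute $c'>0$. The dimensions of the successive kernels sum to at most $2M_1$. The logarithm of the size of the final image of $B$ is $O(M_1k^{-c})$. ∎

**Proof of Theorem 1.** Put $N=|A|$, $M=2b/a\ge2$ and
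$$\rho=\frac{\log N}{C\log M}\ge1 .$$
The implied constants below do not depend on $C$. Suppose that both conclusions fail. Since $\log k\ge Ca\log M$,
$$\frac{\log|A^{(k)}|}{\log k}\le\rho,\qquad\frac{\log|(A+u)^{(k)}|}{\log k}\le M\rho .$$
For large $C$ we also have $k^{-c}\le1/M$, where $c$ is the constant of Lemma 10.

Let $A_0=A\setminus\{0,-u\}$. By Lemma 10, $A_0$ is covered by $e^{O(\rho)}$ cosets of a group of rank $O(\rho)$. Likewise, $A_0+u$ is covered by $e^{O(\rho)}$ cosets of a group of rank $O(M\rho)$.

Each $x\in A_0$ gives a different solution
$$\frac{-x}u+\frac{x+u}u=1$$
of the unit equation. For each pair of cosets, adjoin one generator to each group so that the groups contain the corresponding terms. Apply Theorem 3 with $r=\lceil C_3\rho\rceil$ and $s=\lceil C_3M\rho\rceil$, for a suitable absolute $C_3$. Each pair of cosets accounts for at most $M^{O(\rho)}$ elements $x$. Hence
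$$N\le2+e^{O(\rho)}M^{O(\rho)}\le M^{O(\rho)}=N^{O(1/C)},$$
which is false for large $C$. ∎

**Proof of Corollary 2.** If $|A|\ge2^C$, apply Theorem 1 with $a=b$.

Suppose $|A|<2^C$. If $A$ or $A+u$ contains two nonzero elements whose ratio is not a root of unity, then its $k$-fold product set has at least $k+1>2^{Cb}>|A|^b$ elements.

In the remaining case, embed $\mathbb Q(A,u)$ in $\mathbb C$. The set $A\setminus\{0,-u\}$ lies on a circle centred at $0$ and on a circle centred at $-u$. So $|A|\le4$. If $F\subseteq\mathbb R$, then $A$ and $A+u$ are each contained in a set of the form $\{0,\pm y\}$. As $u\ne0$, this forces $|A|\le2$. ∎

**Proof of Theorem 4(ii).** Let $Y$ be the image of $A$ in $F^*\otimes\mathbb Q$, and let $m$ be the size of the largest fibre of $A\to Y$. The Plünnecke–Ruzsa inequality gives
$$m|Y+Y|\le|A^{(3)}|\le K^3|A|\le K^3m|Y|.$$
By (14), a coset of a group of rank $O(\log K)$ contains at least $K^{-O(1)}|A|$ elements of $A$. Apply part (i) to these elements. ∎

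**Proof of Theorem 5.** It suffices to show that $\max\{|kA|,|A^{(k)}|\}\ge N^b$ whenever $N=|A|\ge2$, $b\ge1$ and $k\ge(2b)^{Cb}$.

If $N\le(2b)^C$, then $|kA|\ge k+1\ge N^b$. Otherwise put $\rho=\log N/(C\log 2b)\ge1$, and suppose that $|A^{(k)}|<N^b$. By Lemma 10, a coset of a group of rank $O(\rho)$ contains at least $Ne^{-O(\rho)}$ elements of $A$. Theorem 4(i) with $t=\lceil2b\rceil\le k$ gives
$$|kA|\ge|tA|\ge\big(Nt^{-O(\rho)}\big)^t\ge N^{t(1-O(1/C))}\ge N^b$$
for large $C$. ∎
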